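# The sharp constant in the sample complexity of quantum state tomography

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the leading constant in the number of copies needed to learn a quantum state of dimension $d$ and rank at most $r$ within trace distance $\varepsilon$, by arbitrary entangled measurements. As $d\to\infty$, $\varepsilon\to0$ and $r/d\to\theta$, this number is $(c(\theta)+o(1))\,rd/\varepsilon^2$. The constant is the value of a variational problem for Gaussian random matrices with a variance profile. The maximally mixed state is not the hardest one to learn.

## Introduction

O'Donnell and Wright [OW] showed that $O(rd/\varepsilon^2)$ copies of a state of rank $r$ on $\mathbb C^d$ suffice to estimate it within trace distance $\varepsilon$. Haah, Harrow, Ji, Wu and Yu [HHJWY] obtained upper and lower bounds of this order up to logarithms, and Scharnhorst, Spilecki and Wright [SSW] proved the matching lower bound for all ranks. The reduction to pure states of Pelecanos, Spilecki, Tang and Wright [PSTW] gives the upper bound with leading constant $1$, which is optimal for $r=1$. For an approach through large deviations see [GMPW]. To our knowledge the optimal constant for mixed states has remained unknown.

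We prove that, for any fixed probability of success in $(0,1)$, the least sufficient number of copies is
$$
(c(\theta)+o(1))\,\frac{rd}{\varepsilon^2}\qquad\text{as } d\to\infty,\ \varepsilon\to0,\ r/d\to\theta\in[0,1], \tag{0.1}
$$
with no relation imposed between $d$ and $\varepsilon$. One has $c(0)=1$. For $\theta>0$ the constant is obtained by maximizing an explicit concave functional over limiting spectra. We have no closed form for this maximum, but we show that $1/4\le c(1)\le 5/16$, whereas states near the maximally mixed one need only the constant $16/(9\pi^2)\approx0.18$. More precisely, we find the optimal error near every state, and a single estimator which attains it everywhere.

The optimal error is $n^{-1/2}$ times a Gaussian Hermitian matrix with variances $\max(p_j,p_k)$, where $n$ is the number of copies and the $p_j$ are the eigenvalues of the state. In fixed dimension and for quadratic losses this matrix is familiar from local asymptotic normality, see Kahn and Guţă [KG] and Lahiry and Nussbaum [LN]. Two further things are needed for (0.1).

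The first is a Gaussian description valid as soon as $n/rd\to\infty$, without any assumption on the gaps between eigenvalues. We get it by passing to coherent states through the random purification channel of Tang, Wright and Zhandry [TWZ], and then measuring in two stages as in Gill and Massar [GM]. Purifications were used for upper bounds in [PSTW], for lower bounds by Yuen [Y], and for attaining the Holevo bound by Zhou [Z].

The second is a proof that the Gaussian measurement is optimal for the trace norm, which is not a quadratic loss. This comes from a weighted form of the correlation inequality of Barthe and Cordero-Erausquin [BC].

Section 1 contains the notations and the two main theorems, which are proved in Section 2. In Section 3 we pass to the limit $d\to\infty$, obtain (0.1), and estimate $c(\theta)$.

## 1. Notations and main results

### 1.1 States and estimators

We write $\|\cdot\|_1$ for the trace norm and $\|\cdot\|_2$ for Euclidean and Hilbert–Schmidt norms. For $1\le r\le d$, let $\mathcal S_{d,r}$ be the set of density matrices on $\mathbb C^d$ of rank at most $r$. An *estimator* using $n$ copies is a measurement (a positive operator valued measure) on $(\mathbb C^d)^{\otimes n}$ whose outcome $\hat\rho$ is a density matrix. Its law in the state $\rho^{\otimes n}$ is denoted by $\mathbb P_\rho$. For $0<\beta<1$, let $n_\beta(d,r,\varepsilon)$ be the least $n$ for which some estimator satisfies
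$$
\mathbb P_\rho\big(\tfrac12\|\hat\rho-\rho\|_1\le\varepsilon\big)\ge\beta\qquad\text{for all }\rho\in\mathcal S_{d,r}.
$$
Throughout we put
$$
h=\sqrt{rd/n}.
$$
In particular $n\ge h^{-2}$.

### 1.2 A Gaussian matrix

The standard Gaussian measure $\gamma$ on $\mathbb C^D$ has density $\pi^{-D}e^{-\|z\|_2^2}$. Let $E$ be the space of complex $d\times r$ matrices. For $a=(a_1\ge\dots\ge a_r\ge0)$, let $A\in E$ have diagonal $a$ and zeros elsewhere, and define the real linear map
$$
T_a(z)=zA^*+Az^*,\qquad z\in E .
$$
This is the differential at $A$ of $M\mapsto MM^*$. Hölder's inequality gives
$$
\|T_a(z)-T_b(z)\|_1\le2\|z\|_2\,\|a-b\|_2 . \tag{1.1}
$$

Let $\xi\in E$ have independent standard Gaussian entries $\xi_{jk}$ for $j>k$, and zeros elsewhere. Put
$$
W_a=T_a(\xi),\qquad m(a)=\mathbb E\|W_a\|_1 .
$$
Thus $W_a$ is a $d\times d$ Hermitian matrix with zero diagonal. Its entry $(j,k)$, for $j\neq k$, has variance $\max(a_j^2,a_k^2)$, where $a_j=0$ for $j>r$. If $\rho\in\mathcal S_{d,r}$ has eigenvalues $a_j^2$ we write $m(\rho)=m(a)$, and we let
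$$
m_*=m_*(d,r)=\max_{\rho\in\mathcal S_{d,r}}m(\rho).
$$

**Lemma 1.2.** *For $1\le \ell\le r$ one has $\ 2\sqrt{\ell d}\,(1-\ell/d)\le m_*\le2\sqrt{rd}$.*

*Proof.* The upper bound follows from (1.1) with $b=0$. For the lower bound assume $\ell<d$, and take $a_1=\dots=a_\ell=\ell^{-1/2}$ and the other $a_j$ zero. Let $S=I_\ell\oplus(-I_{d-\ell})$. Then
$$
\|W_a\|_1\ge\tfrac12\|W_a-SW_aS\|_1=2\ell^{-1/2}\|G\|_1,
$$
where $G$ is a standard Gaussian $(d-\ell)\times\ell$ matrix. One has $\mathbb E\operatorname{tr}G^*G=\ell(d-\ell)$ and $\mathbb E\operatorname{tr}(G^*G)^2=\ell(d-\ell)d$. Hölder's inequality then gives $\mathbb E\|G\|_1\ge\ell(d-\ell)/\sqrt d$. ∎

Taking $\ell=\lceil r/2\rceil$ shows that $m_*$ has the order of $\sqrt{rd}$, uniformly for $d\ge3$.

### 1.3 The optimal error

The first theorem provides an estimator whose error at each state $\rho$ is $m(\rho)/\sqrt n+o(h)$.

**Theorem 1.** *There is an absolute constant $C$ such that, for all $n,d,r$, some estimator with values in $\mathcal S_{d,r}$ satisfies*
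$$
\mathbb E_\rho\Big|\,\|\hat\rho-\rho\|_1-\frac{m(\rho)}{\sqrt n}\,\Big|\le C\,h\,(h^{1/2}+d^{-1/2})\qquad\text{for all }\rho\in\mathcal S_{d,r}.
$$

The second says that this cannot be improved on any neighbourhood which is large compared with $h$.

**Theorem 2.** *Consider a sequence of triples $(n,d,r)$ with $d\to\infty$ and $h\to0$. Along it take arbitrary estimators $\hat\rho$, states $\rho_0\in\mathcal S_{d,r}$, and numbers $\omega\to\infty$. Then for every $\delta>0$*
$$
\inf_{\substack{\rho\in\mathcal S_{d,r}\\ \|\rho-\rho_0\|_1\le\omega h}}\ \mathbb P_\rho\Big(\|\hat\rho-\rho\|_1\le\frac{m(\rho_0)}{\sqrt n}-\delta h\Big)\longrightarrow0 .
$$

Together they determine the sample complexity.

**Corollary 1.** *Fix $\beta\in(0,1)$. As $d\to\infty$ and $\varepsilon\to0$, uniformly in $1\le r\le d$,*
$$
n_\beta(d,r,\varepsilon)=(1+o(1))\,\frac{m_*(d,r)^2}{4\varepsilon^2}.
$$

*Proof.* Fix $\lambda>0$ and let $n\sim\lambda m_*^2/4\varepsilon^2$. Then $m_*/\sqrt n\sim2\varepsilon/\sqrt\lambda$, and by Lemma 1.2 $h$ has the order of $\varepsilon$. If $\lambda>1$, Theorem 1 and Markov's inequality give a probability of success tending to $1$, uniformly on $\mathcal S_{d,r}$. If $\lambda<1$, Theorem 2 with $m(\rho_0)=m_*$ shows that the worst case probability of success of any estimator tends to $0$. Since copies may be discarded, the same holds for all smaller $n$. ∎

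## 2. Proofs of the two theorems

### 2.1 Coherent states

Let $\mathcal F=\bigoplus_{q\ge0}\operatorname{Sym}^q(E)$ be the Fock space over $E$, with annihilation operators $b_{jk}$ and coherent vectors
$$
|z\rangle=e^{-\|z\|_2^2/2}\sum_{q\ge0}\frac{z^{\otimes q}}{\sqrt{q!}},\qquad z\in E .
$$
We use the following standard facts, see [Ho].

1. Translations and unitary maps of $E$ are implemented on coherent vectors, up to phases, by unitary operators. A beam splitter turns $|\sqrt{N_1+N_2}\,z\rangle$ into $|\sqrt{N_1}\,z\rangle\otimes|\sqrt{N_2}\,z\rangle$.
2. The heterodyne measurement of $|z\rangle$ has outcome $z+g$, with $g$ standard Gaussian.
3. The number $q$ of particles in $|z\rangle$ is Poisson with mean $\|z\|_2^2$. Measuring it leaves the vector $(z/\|z\|_2)^{\otimes q}$.

We identify $E$ with $\mathbb C^d\otimes\mathbb C^r$, so that a unit vector $M\in E$ is a purification of $MM^*$. Let $[M]$ be the projection on this vector. The next lemma is the random purification theorem of [TWZ], in the form used in [PSTW]. We recall its short proof.

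**Lemma 2.1.** *For every $q$ there is a channel from $(\mathbb C^d)^{\otimes q}$ to $\operatorname{Sym}^q(E)$ which, for every unit vector $M\in E$, maps $(MM^*)^{\otimes q}$ to $\int_{U(r)}[MV]^{\otimes q}\,dV$.*

*Proof.* By Schur–Weyl duality, $(\mathbb C^d)^{\otimes q}=\bigoplus_\lambda V^d_\lambda\otimes S_\lambda$, where $V^d_\lambda$ and $S_\lambda$ are irreducible representations of $U(d)$ and of the symmetric group. Hence
$$
\operatorname{Sym}^q(E)=\bigoplus_\lambda V^d_\lambda\otimes V^r_\lambda\otimes\mathbb C\,\Omega_\lambda ,
$$
where $\lambda$ has at most $r$ rows and $\Omega_\lambda\in S_\lambda\otimes S_\lambda$ is the invariant unit vector, which is maximally entangled. By Schur's lemma the integral has the form $\bigoplus_\lambda\sigma_\lambda\otimes(I/\dim V_\lambda^r)\otimes[\Omega_\lambda]$. Its partial trace is $(MM^*)^{\otimes q}$, which therefore equals $\bigoplus_\lambda\sigma_\lambda\otimes(I/\dim S_\lambda)$.

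The channel measures $\lambda$, discards $S_\lambda$, and appends $(I/\dim V^r_\lambda)\otimes[\Omega_\lambda]$. If $\lambda$ has more than $r$ rows it returns a fixed state. ∎

Suppose that we choose $q$ according to the Poisson law of mean $N$, and apply this channel to $q$ copies of $\rho=MM^*$. Since $U(r)$ contains the scalars, the result is
$$
\int_{U(r)}|\sqrt N\,MV\rangle\langle\sqrt N\,MV|\,dV. \tag{2.1.1}
$$

### 2.2 The estimator

We need to measure only $T_a(z)$, and this can be done with less noise than by measuring $z$.

**Lemma 2.2.** *Let $a_1>\dots>a_r>0$. There is a measurement on $\mathcal F$ whose outcome in the state $|z\rangle$, for every $z\in E$, has the law of $T_a(z+\xi+\xi')$. Here $\xi$ is as in Section 1.2, and $\xi'$ is an independent diagonal matrix with standard Gaussian entries.*

*Proof.* For $k<j\le r$ one has $T_a(z)_{jk}=a_kz_{jk}+a_j\bar z_{kj}$. The operator
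$$
c=\frac{a_kb_{jk}+a_jb_{kj}^*}{(a_k^2-a_j^2)^{1/2}}
$$
satisfies $[c,c^*]=1$. It is the image of $b_{jk}$ under a two-mode squeezing. In the state $|z\rangle$ the mode $c$ is Gaussian, with mean $\mu=T_a(z)_{jk}/(a_k^2-a_j^2)^{1/2}$ and
$$
\langle(c-\mu)^2\rangle=0,\qquad\langle(c-\mu)(c-\mu)^*\rangle=\frac{a_k^2}{a_k^2-a_j^2}.
$$
Measure $c$ by heterodyning and multiply the outcome by $(a_k^2-a_j^2)^{1/2}$. The result is $T_a(z)_{jk}+a_k\xi_{jk}$, with $\xi_{jk}$ standard Gaussian.

The remaining entries on or below the diagonal which do not vanish identically are $a_kz_{jk}$ for $k\le r<j$, and $2a_k\operatorname{Re}z_{kk}$. For these we heterodyne $b_{jk}$ and $b_{kk}$. All these measurements act on disjoint sets of modes of a product state, so their errors are independent. ∎

*Proof of Theorem 1.* The left hand side is at most $2+2h$ for any estimator, so we may assume $h\le1/16$. Put
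$$
\eta=\sqrt h,\qquad N_1=\eta n,\qquad N_2=(1-2\eta)n\ge n/2 .
$$
We prepare the state (2.1.1) with $N=N_1+N_2$. If this calls for more than $n$ copies we return a fixed state. That event has probability at most $e^{-\eta^2n/2}\le e^{-1/(2h)}$, so it changes the expectation by $O(h^2)$, and we ignore it. Conditioning on $V$, we may then assume that we hold
$$
|\sqrt{N_1}\,M\rangle\otimes|\sqrt{N_2}\,M\rangle,\qquad MM^*=\rho ,
$$
for some fixed unknown $M\in E$.

Heterodyning the first factor gives $M_0=M+g/\sqrt{N_1}$, with
$$
\mathbb E\|M_0-M\|_2^2=rd/N_1=h^{3/2}. \tag{2.2.1}
$$
Let $M_0=UAV_0^*$ be a singular value decomposition. Almost surely $a_1>\dots>a_r>0$. By a rotation and a translation we turn the second factor into $|z\rangle$, where
$$
U^*MV_0=A+z/\sqrt{N_2},\qquad\|z\|_2^2=N_2\|M_0-M\|_2^2 .
$$

Lemma 2.2 now yields $Y=T_a(z+\xi+\xi')$, with $\xi,\xi'$ independent of $M_0$. Let $\hat z$ be the solution of $T_a(\hat z)=Y$ of least norm, so that $\|\hat z\|_2\le\|z+\xi+\xi'\|_2$. We return
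$$
\hat\rho=U\,\frac{\hat M\hat M^*}{\|\hat M\|_2^2}\,U^*,\qquad\hat M=A+\hat z/\sqrt{N_2},
$$
or a fixed element of $\mathcal S_{d,r}$ if $\hat M=0$.

To estimate the error, write
$$
\hat M\hat M^*-U^*\rho U=\frac{T_a(\xi)}{\sqrt{N_2}}+R,\qquad R=\frac{T_a(\xi')}{\sqrt{N_2}}+\frac{\hat z\hat z^*-zz^*}{N_2}.
$$
Since $T_a(\xi)$ has trace zero, normalizing $\hat M\hat M^*$ moves it by $|\operatorname{tr}R|\le\|R\|_1$ in trace norm. Therefore
$$
\Big|\,\|\hat\rho-\rho\|_1-\frac{\|T_a(\xi)\|_1}{\sqrt{N_2}}\Big|\le2\|R\|_1 .
$$
We have $\mathbb E\|a\|_2\le2$, $\mathbb E\|\xi'\|_2^2=r$ and $\mathbb E\|\xi+\xi'\|_2^2\le rd$. By (1.1) and (2.2.1),
$$
\mathbb E\|R\|_1=O\big(\sqrt{r/n}+h^{3/2}+h^2\big)=O\big(hd^{-1/2}+h^{3/2}\big).
$$

Let $\alpha$ be the vector of singular values of $M$, so that $m(\rho)=m(\alpha)$. Mirsky's inequality gives $\|a-\alpha\|_2\le\|M_0-M\|_2$. By (1.1) it follows that
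$$
N_2^{-1/2}\,\mathbb E\|T_a(\xi)-T_\alpha(\xi)\|_1=O(h^{7/4}).
$$
The function $\xi\mapsto\|T_\alpha(\xi)\|_1$ is $2$-Lipschitz, so its variance is at most $2$ by the Gaussian Poincaré inequality. Replacing it by its mean $m(\rho)$ costs $O(n^{-1/2})=O(hd^{-1/2})$. Finally, $m(\rho)(N_2^{-1/2}-n^{-1/2})=O(h\eta)=O(h^{3/2})$. The theorem follows by adding these errors. ∎

### 2.3 A correlation inequality

Let $w_1,\dots,w_D$ be positive integers. In this subsection a function on $\mathbb C^D$ is called *invariant* if it is unchanged by the maps $(z_j)\mapsto(e^{iw_j\varphi}z_j)$, $\varphi\in\mathbb R$. When all the weights are equal, the next lemma is a case of the inequality of [BC]. We adapt their semigroup proof by giving each coordinate its own speed.

**Lemma 2.3.** *Let $f:\mathbb C^D\to\mathbb R$ be convex, Lipschitz and invariant. For every holomorphic polynomial $F$,*
$$
\int f\,|F|^2\,d\gamma\ge\int f\,d\gamma\int|F|^2\,d\gamma .
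$$

*Proof.* In $L^2(\gamma)$ the adjoints of $\partial_j$ and $\bar\partial_j$ are $\partial_j^*=z_j-\bar\partial_j$ and $\bar\partial_j^*=\bar z_j-\partial_j$. Each of $\partial_j,\partial_j^*$ commutes with each of $\bar\partial_k,\bar\partial_k^*$. Put
$$
\mathcal N=\sum_jw_j\partial_j^*\partial_j,\qquad\mathcal N'=\sum_jw_j\bar\partial_j^*\bar\partial_j .
$$
Then $-(\mathcal N+\mathcal N')$ generates the Ornstein–Uhlenbeck semigroup
$$
f_t(z)=\int f\big((e^{-w_jt}z_j+\sqrt{1-e^{-2w_jt}}\,y_j)_j\big)\,d\gamma(y).
$$
For $t>0$ the function $f_t$ is smooth, convex and invariant, and its derivatives are bounded.

The operator $\mathcal N-\mathcal N'=\sum_jw_j(z_j\partial_j-\bar z_j\bar\partial_j)$ annihilates invariant functions. Hence $(\mathcal N+\mathcal N')^2f_t=4\mathcal N\mathcal N'f_t$. For $\psi(t)=\int f_t|F|^2d\gamma$, integration by parts gives
$$
\psi''(t)=4\int\sum_{j,k}w_jw_k\,(\partial_j\bar\partial_kf_t)\,\overline{\partial_jF}\,\partial_kF\;d\gamma .
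$$
This is nonnegative, because the complex Hessian of a convex function is positive semidefinite.

Thus $\psi$ is convex. It is continuous on $[0,\infty)$ and tends to $\int f\,d\gamma\int|F|^2d\gamma$ at infinity. A convex function with a finite limit at infinity is nonincreasing, which proves the lemma. ∎

We now convert this bound on means into a bound on probabilities. The last step of the proof is the argument of Davis and Kahan [DK].

**Lemma 2.4.** *Let $f\ge0$ be convex, $2$-Lipschitz and invariant, with $\int f\,d\gamma\ge m$. For every entire $F\in L^2(\gamma)$ and every $x>0$,*
$$
\int_{\{f\le m-x\}}|F|^2\,d\gamma\le x^{-2}\int|F|^2\,d\gamma .
$$

*Proof.* We may assume $x\le m$. Let $\mathcal P_q$ be the span of the monomials $z^\nu$ with $\sum_jw_j\nu_j=q$. It is finite dimensional, since the weights are positive. The set $K=\{f\le m-x\}$ is invariant, so the spaces $\mathcal P_q$ are mutually orthogonal both in $L^2(\gamma)$ and in $L^2(K,\gamma)$. It is therefore enough to show that the restriction map $B:\mathcal P_q\to L^2(K,\gamma)$ has norm at most $1/x$.

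Let $P$ be the orthogonal projection of $L^2(\gamma)$ on the entire functions. By invariance, $HF=P(fF)$ defines a self-adjoint operator on $\mathcal P_q$. Lemma 2.3 says that $H\ge m$.

The operator $\sum_j\bar\partial_j^*\bar\partial_j$ has spectrum $\{0,1,2,\dots\}$, and its kernel is the range of $P$. Since $\sum_j|\bar\partial_jf|^2=|\nabla f|^2/4\le1$ almost everywhere, we get, for $F\in\mathcal P_q$,
$$
\|fF-HF\|^2_{L^2(\gamma)}\le\sum_j\|F\,\bar\partial_jf\|^2_{L^2(\gamma)}\le\|F\|^2_{L^2(\gamma)} .
$$
So $Q=fB-BH$ has norm at most $1$. Now $B=(fB-Q)H^{-1}$, and $0\le f\le m-x$ on $K$. Hence $m\|B\|\le(m-x)\|B\|+1$, that is $\|B\|\le1/x$. ∎

### 2.4 The lower bound

The key result is the following, which applies to arbitrary measurements on Fock space.

**Lemma 2.5.** *Let $\|a\|_2=1$, $s>0$ and $\kappa=s/\sqrt{1+s^2}$. Let $z=sg$, with $g$ standard Gaussian in $E$. Let $X$ be the outcome of a measurement of $|z\rangle$, taking finitely many values in the Hermitian $d\times d$ matrices. Then for all $x>0$*
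$$
\mathbb P\big(\|X-T_a(z)\|_1\le\kappa\,(m(a)-x)\big)\le x^{-2}.
$$

*Proof.* We first show that, for every Hermitian $X$ and every entire $F\in L^2(E,\gamma)$,
$$
\int_{\{\|T_a(y)-X\|_1\le m(a)-x\}}|F(y)|^2\,d\gamma(y)\le x^{-2}\int|F|^2\,d\gamma. \tag{2.4.1}
$$
Let $\ell$ be the number of nonzero $a_k$. Let $E_0\subset E$ be the complex subspace of matrices supported on the entries $(j,k)$ with $k\le\ell$ and $j>k$. Write $y=\zeta+y'$ with $\zeta\in E_0$ and $y'\perp E_0$. By Fubini's theorem we may fix $y'$, absorb $T_a(y')$ into $X$, and prove the inequality on $E_0$.

Translations and unitary maps of $E_0$ preserve the class of finite measures $|F|^2d\gamma$ with $F$ entire. We use them to make $X$ diagonal. Since $T_a(\zeta)_{jk}=a_k\zeta_{jk}$ for $k\le\ell$ and $j>k$, a translation of $\zeta$ removes all off-diagonal entries of $X$ outside its lower right block of size $d-\ell$. For a unitary $U=I_\ell\oplus U'$ one has $UE_0=E_0$ and $UT_a(\zeta)U^*=T_a(U\zeta)$. So this block can be diagonalized as well.

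For diagonal $X$, the function $f(\zeta)=\|T_a(\zeta)-X\|_1$ is convex, and it is $2$-Lipschitz by (1.1). Conjugating by $\operatorname{diag}(e^{ij\varphi})_{j}$ shows that it is invariant for the weights $w_{jk}=j-k>0$. Also $f(\zeta)+f(-\zeta)\ge2\|T_a(\zeta)\|_1$, so $\int f\,d\gamma\ge m(a)$. Lemma 2.4 now gives (2.4.1).

Put $D=rd$. For a value $X$ of the measurement, let $\chi_X(z)$ be the indicator of the event in the statement. For $\psi\in\mathcal F$ one has $|\langle\psi|y\rangle|^2=|F(y)|^2e^{-\|y\|_2^2}$, with $F$ entire and $\int|F|^2d\gamma=\|\psi\|^2$. Thus (2.4.1), applied to $X/\kappa$, says that
$$
\Theta_X:=\pi^{-D}\int\chi_X(\kappa y)\,|y\rangle\langle y|\,dy\le x^{-2}I .
$$

Let $\Lambda$ act as $\kappa^q$ on $\operatorname{Sym}^q(E)$. Then
$$
\Lambda|y\rangle=e^{-(1-\kappa^2)\|y\|_2^2/2}|\kappa y\rangle,\qquad\operatorname{tr}\Lambda^2=(1-\kappa^2)^{-D}.
$$
Since $\kappa^2/s^2=1-\kappa^2$, the substitution $z=\kappa y$ gives
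$$
\mathbb E\big[\chi_X(z)\,|z\rangle\langle z|\big]=(1-\kappa^2)^D\,\Lambda\Theta_X\Lambda\le x^{-2}(1-\kappa^2)^D\Lambda^2 .
$$
If $(\Pi_X)$ are the operators of the measurement, the probability to be estimated is therefore at most
$$
x^{-2}(1-\kappa^2)^D\sum_X\operatorname{tr}(\Pi_X\Lambda^2)=x^{-2}.\qquad∎
$$

*Proof of Theorem 2.* After a change of basis, $\rho_0=AA^*$ with $\|a\|_2=1$. Put
$$
s=\min(h^{-1},d,\omega)^{1/4}\to\infty,\qquad N=(1+\sqrt h\,)\,n .
$$
With $z=sg$ as in Lemma 2.5, consider the random state
$$
\rho=\frac{MM^*}{\|M\|_2^2}\in\mathcal S_{d,r},\qquad M=A+z/\sqrt N .
$$
One has $MM^*=\rho_0+T_a(z)/\sqrt N+zz^*/N$ and $\|\rho-MM^*\|_1=\big|\|M\|_2^2-1\big|$. Hence
$$
\big\|\sqrt N(\rho-\rho_0)-T_a(z)\big\|_1\le R:=2|\operatorname{tr}A^*z|+2\|z\|_2^2/\sqrt N. \tag{2.4.2}
$$
Moreover
$$
\mathbb ER\le2s+2s^2h\sqrt{rd}=o(\sqrt{rd}).
$$
By (1.1) it follows that $\mathbb E\|\rho-\rho_0\|_1=O(sh)=o(\omega h)$. So $\|\rho-\rho_0\|_1\le\omega h$ with probability tending to $1$.

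We simulate the estimator on the state $|z\rangle$. Translate it to $|\sqrt N\,M\rangle$ and count the particles. If there are at least $n$, keep $n$ of them and discard their factors $\mathbb C^r$. This leaves exactly $\rho^{\otimes n}$, to which we apply the estimator. Otherwise return $\rho_0$.

Given $z$, the number of particles is Poisson with mean at least $N-2\sqrt N|\operatorname{tr}A^*z|$. Since $s\sqrt N=O(h^{3/4}n)$, this mean exceeds $(1+\sqrt h/2)n$ with probability tending to $1$. In that case, by Chebyshev's inequality, there are fewer than $n$ particles with probability $O(1/(hn))=O(h)$. The joint law of $(z,\hat\rho)$ in the simulation is thus within $o(1)$ of the true one in total variation.

Let $X$ be $\sqrt N(\hat\rho-\rho_0)$, rounded within trace norm $1$ to a finite set. We apply Lemma 2.5 with $x=d^{1/4}$, together with (2.4.2). With probability tending to $1$,
$$
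\sqrt N\,\|\hat\rho-\rho\|_1\ge\kappa\big(m(\rho_0)-d^{1/4}\big)-1-R .
$$
Here $\kappa\to1$, $N/n\to1$, $m(\rho_0)\le2\sqrt{rd}$, and $R/\sqrt{rd}\to0$ in probability. Consequently the average over our random $\rho$ of
$$
\mathbb P_\rho\big(\|\hat\rho-\rho\|_1\le m(\rho_0)/\sqrt n-\delta h\big)
$$
tends to $0$. As $\rho$ lies in the prescribed neighbourhood with probability tending to $1$, the infimum over that neighbourhood tends to $0$. ∎

## 3. Asymptotics of the constant

### 3.1 The variational formula

By a *profile* we mean a nonincreasing step function $p:(0,1]\to[0,\infty)$ with finitely many steps. Let $S_p$ be the integral operator on $(0,1]$ with kernel $p(\min(x,y))$.

We use the following form of the limit theorem for matrices with a variance profile, see [Gi], [Sh]. Consider Hermitian $d\times d$ matrices with zero diagonal, whose entries below the diagonal are independent centered complex Gaussians of variance $p(\min(j,k)/d)/d$. Their mean spectral distribution converges in moments to a compactly supported symmetric probability measure $\mu_p$. For $t>0$ one has
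$$
\int\frac{t}{t^2+x^2}\,\mu_p(dx)=\int_0^1v_t,
$$
where $v_t$ is the unique positive solution of
$$
\frac1{v_t}=t+S_pv_t. \tag{3.1.1}
$$
This is a finite system of equations, since $v_t$ is constant on each step of $p$. From $|x|=\frac2\pi\int_0^\infty\frac{x^2}{t^2+x^2}\,dt$ we get
$$
J(p):=\int|x|\,\mu_p(dx)=\frac2\pi\int_0^\infty\Big(1-t\int_0^1v_t\Big)dt=\frac2\pi\int_0^\infty\langle v_t,S_pv_t\rangle\,dt. \tag{3.1.2}
$$
Note that $J(\lambda p)=\sqrt\lambda\,J(p)$. We define $c(0)=1$ and, for $0<\theta\le1$,
$$
c(\theta)=\frac1{4\theta}\,\sup\Big\{J(p)^2:\ p\text{ a profile},\ \int_0^1p=1,\ p=0\text{ on }(\theta,1]\Big\}. \tag{3.1.3}
$$

**Theorem 3.** *Fix $\beta\in(0,1)$. As $d\to\infty$, $\varepsilon\to0$ and $r/d\to\theta\in[0,1]$,*
$$
n_\beta(d,r,\varepsilon)=(c(\theta)+o(1))\,\frac{rd}{\varepsilon^2}.
$$

*Proof.* By Corollary 1 we must show that $m_*^2/4rd\to c(\theta)$. For $\theta=0$ this is Lemma 1.2 with $\ell=r$. Let $\theta>0$.

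To a vector $a$ we associate the function $f_a(x)=\sqrt d\,a_{\lceil dx\rceil}$ on $(0,1]$, whose $L^2$ norm is $\|a\|_2$. Applying the triangle inequality to $W_a-W_b$, one column of $\xi$ at a time, gives
$$
\frac{|m(a)-m(b)|}d\le\frac2{\sqrt d}\sum_k|a_k-b_k|=2\|f_a-f_b\|_{L^1}. \tag{3.1.4}
$$
This holds for vectors of any length up to $d$. For a profile $p$ let $b_k=\sqrt{p(k/d)/d}$, $1\le k\le d$. Then $f_b\to\sqrt p$ in $L^1$, and $m(b)/d\to J(p)$ by the limit theorem.

Let $p$ be as in (3.1.3). Keep the first $r$ coordinates of $b$ and normalize them to a unit vector $a$. Then $f_a\to\sqrt p$ in $L^1$, so $\liminf m_*/d\ge J(p)$ by (3.1.4).

Conversely, let $a$ be a unit vector with $m(a)=m_*$, and extend $f=f_a$ by zero to the right of $1$. Fix an integer $K$. Let $g$ be equal to $f((k+1)/K)$ on $((k-1)/K,k/K]$, for $1\le k\le K$. Then $f(x+2/K)\le g(x)\le f(x+1/K)$, and hence
$$
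\|f-g\|_{L^1}\le\int_0^{2/K}f\le\sqrt{2/K}.
$$
Moreover $\|g\|_{L^2}\le1$, and $g$ vanishes on $(\theta,1]$ for large $d$.

These functions $g$ lie in a compact subset of a space of dimension $K$. Take a subsequence which realizes $\limsup m_*/d$ and along which $g$ converges. Its limit is $\sqrt p$, for a profile $p$ supported in $(0,\theta]$ with $\int p\le1$. By (3.1.4) and the homogeneity of $J$,
$$
\limsup m_*/d\le J(p)+2\sqrt{2/K}\le\sqrt{4\theta c(\theta)}+2\sqrt{2/K}.
$$
Letting $K\to\infty$ ends the proof. ∎

### 3.2 Flat spectra and explicit bounds

The functional $J$ can be computed exactly for a flat spectrum of relative rank at most $1/2$. Together with concavity, this locates $c(\theta)$.

**Proposition 3.2.** *For $0<\theta\le1/2$ one has $J(\theta^{-1}1_{(0,\theta]})=2\sqrt{\theta(1-\theta)}$ and*
$$
1-\theta\le c(\theta)\le1-\tfrac34\theta .
$$
*For $1/2\le\theta\le1$ one has $\ \frac14\le\theta\,c(\theta)\le\frac5{16}$.*

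*Proof.* Let $\theta\le1/2$, $b=1-\theta$ and $p=1_{(0,\theta]}$. The solution of (3.1.1) takes a value $v_1$ on $(0,\theta]$ and a value $v_2$ on $(\theta,1]$. It is parametrized by $u>0$:
$$
v_1=\frac u{u^2+b},\qquad v_2=\frac1u,\qquad t=u-\theta v_1 .
$$
Since $\theta\le b$, the variable $t$ increases from $0$ to $\infty$ with $u$. Using $dt=du-\theta\,dv_1$ one finds
$$
\int_0^\infty v_1^2\,dt=\frac\pi{4\sqrt b},\qquad\int_0^\infty v_1v_2\,dt=\frac\pi{2\sqrt b}-\frac{\pi\theta}{8b^{3/2}}. \tag{3.2.1}
$$
As $\langle v_t,S_pv_t\rangle=\theta^2v_1^2+2\theta b\,v_1v_2$, formula (3.1.2) gives $J(p)=2\theta\sqrt b$. This proves the first assertion and both lower bounds.

For the upper bounds, associate with any profile $q$ the functional
$$
\Phi_{q,t}(v)=t\int v+\tfrac12\langle v,S_qv\rangle-\int\log(tv)-1 .
$$
It is defined on positive functions $v$ which are constant on the intervals of a finite partition adapted to $p$ and $q$. It has a positive definite Hessian in the variables $\log v$, and its critical equation is (3.1.1) for $q$.

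Its minimum $\phi_q(t)$ therefore has derivative $\int\frac t{t^2+x^2}\mu_q(dx)-\frac1t$. Also $0\le\phi_q(t)\le\Phi_{q,t}(1/t)=O(t^{-2})$. It follows that
$$
\phi_q(t)=\tfrac12\int\log(1+x^2/t^2)\,\mu_q(dx),\qquad J(q)=\frac2\pi\int_0^\infty\phi_q(t)\,dt .
$$
In particular $J$ is concave, since $\Phi_{q,t}$ is affine in $q$.

Now evaluate $\Phi_{\lambda q,t}$ at the solution $v_t$ belonging to $p$, and integrate in $t$. By (3.1.2),
$$
\sqrt\lambda\,J(q)\le\tfrac12J(p)+\tfrac\lambda2B(q),\qquad B(q)=\frac2\pi\int_0^\infty\langle v_t,S_qv_t\rangle\,dt .
$$
Optimizing in $\lambda>0$ gives
$$
J(q)^2\le J(p)\,B(q). \tag{3.2.2}
$$

A profile of integral $1$ is a convex combination of the profiles $q_x=x^{-1}1_{(0,x]}$, and $B$ is linear. So it is enough to bound $B(q_x)$. Put $V=\theta v_1+bv_2$. For $x\le\theta$ one has
$$
\langle v_t,S_{q_x}v_t\rangle=\frac{V^2-(V-xv_1)^2}{x}\le2v_1V .
$$
By (3.2.1), $B(q_x)\le2\sqrt b+\theta/(2\sqrt b)$. Then (3.2.2) gives $J(q)^2\le4\theta b+\theta^2$ for $q$ supported in $(0,\theta]$. This is the bound $c(\theta)\le1-\frac34\theta$.

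Finally take $\theta=b=1/2$, so that the preceding estimate reads $B(q_x)\le\frac52\sqrt b$ for $x\le1/2$. In this case $t=u^3/(u^2+b)$, and an integration by parts gives $\int_0^\infty v_2^2\,dt=\pi/\sqrt b$. Together with (3.2.1) this yields $\int_0^\infty V^2dt=\pi\sqrt b$. For $x>1/2$ we then have
$$
B(q_x)=\frac2{\pi x}\int_0^\infty\big(V^2-(1-x)^2v_2^2\big)\,dt=2\sqrt b\,\Big(4-2x-\frac1x\Big)\le2\sqrt b\,(4-2\sqrt2)<\tfrac52\sqrt b .
$$
By (3.2.2), $J(q)^2\le\frac52b=\frac54$ for every profile $q$ of integral $1$. This is the last bound. ∎

**Remark.** For the maximally mixed state, $\mu_p$ is the standard semicircle law and $J(p)=8/(3\pi)$. By Theorems 1 and 2, learning the states near it takes $(16/(9\pi^2)+o(1))\,d^2/\varepsilon^2$ copies. Near a normalized projection of rank $d/2$ the constant is $1/4$.

The squeezing in Lemma 2.2 matters for the constant. If one heterodynes every mode instead, which amounts to estimating the whole purification, the variances $\max(a_j^2,a_k^2)$ become $a_j^2+a_k^2$. At the maximally mixed state this doubles the constant to $32/(9\pi^2)$, which exceeds $5/16$ and hence $c(1)$.

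Our linearization of $M\mapsto MM^*$ requires $\varepsilon\to0$. For fixed $\varepsilon$, the limit of $n_\beta(d,d,\varepsilon)/d^2$ is not determined here.
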